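# Linear bounds in the periodicity theorem and the growth of the stable stems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The periodicity theorem of Hopkins and Smith and its equivariant analogue produce self maps but do not control their periods. We prove a bound on the period that is linear in the size of the complex. It holds at every prime and height, with or without a group action, and it is sharp in general. It follows that generalized Moore spectra exist throughout the range allowed by algebra, up to a constant factor. It also follows that the average $p$-rank of the first $T$ stable stems grows faster than every power of $\log T$. The main tool is a Frobenius for filtered $\mathbb E_2$-rings over the sphere spectrum.

## 1. Introduction

Fix a prime $p$. Everything is $p$-local, and $(i)_p$ denotes the largest power of $p$ dividing $i$.

### Previous results

Hopkins and Smith [HS] proved that every finite spectrum of type $n$ has a $v_n$-self map. Balderrama, Hou and Zhang [BHZ] constructed equivariant self maps at height one for cyclic and generalized quaternion groups, with periods that are explicit in the size of the complex. Burklund, Hausmann, Levy and Meier [BHLM] have since proved a periodicity theorem for all finite groups at all heights.

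Both general theorems are asymptotic: they realize an unspecified power of an algebraic self map. But it is the period that determines how many elements of the stable stems a self map produces.

Algebra predicts linear growth. By work of Baird and Tsukada [MRW, Ts], the sequence $(p^{i_0},v_1^{i_1},\dots,v_n^{i_n})$ in $BP_*$ is invariant exactly when
$$(i_1)_p\ge p^{i_0-1}\quad\text{and}\quad (i_k)_p\ge p^{i_0-1}i_{k-1}\ \text{ for } k\ge2. \tag{1}$$
The reason is the Frobenius: if $x$ is defined modulo an ideal $I$, then $x^{p^j}$ is defined modulo $(p,I^{p^j})$. For algebras over $\mathbb F_p$, the Kudo transgression theorem is a homotopical form of this fact. It does not apply to finite spectra.

The usual substitute is the Leibniz rule, which at best doubles the power of $I$ at each step. In this way Oka [O1] constructed elements $\beta_{sp^n/i}$ for $p\ge5$ and $i\le 2^{n-2}p$, whereas algebra allows $i$ up to about $p^n$. (Lin [Li] claimed the range $i<p^n$. As far as I know, that argument depends on a proof of the survival of $h_0h_{n+1}$ in which a gap was later found. Hong and Wang [HW] treat $n=2$.)

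This loss limits what is known about the size of the stable stems. Burklund [B1] observed that the known families, including Oka's, contribute only $O(1)$ to the average $p$-rank, and he posed the problem of doing better. Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski have announced that the disproof of the telescope conjecture [BHLS] gives an unbounded average. The rates I know of from those announcements are at most logarithmic.

### New results

A *tensor category* $\mathcal C$ will mean a small, idempotent complete, $p$-local, stably symmetric monoidal $\infty$-category in which every object is dualizable. Examples are finite spectra and compact $G$-spectra for a compact Lie group $G$. Equalities of maps are up to homotopy, and "$p^kY=0$" means $p^k\mathrm{id}_Y=0$. We use the following terms.

- An invertible object $\ell$ is *even* if the swap on $\ell\otimes\ell$ is the identity. Examples are $S^{2d}$ and $S^\beta$ for $\beta\in RU(G)$.
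- A map $f\colon\ell\otimes V\to V$ is *central* if $\ell$ is even and $f\otimes V=V\otimes f$.
- Let $E$ be an $\mathbb E_2$-algebra in $\operatorname{Ind}\mathcal C$, such as $BP$ [BM]. The map $f$ has *$E$-value* $v\in[\ell,E]$ if the $E$-module map $E\otimes f$ is multiplication by $v$.
- The *level* $\operatorname{lev}_V(Y)$ is the least $r$ such that $Y$ is a retract of an iterated extension of $r$ objects of the form $V\otimes P$. It is finite exactly when $Y$ lies in the thick ideal generated by $V$.

**Theorem A.** *Let $f\colon\ell\otimes V\to V$ be central. Let $j\ge0$, $k\ge1$ and $N=p^{j+k}$. If*
$$p^kY=0\quad\text{and}\quad\operatorname{lev}_V(Y)\le(p-1)p^j+1,$$
*then there is a map $g\colon\ell^N\otimes Y\to Y$ with $V\otimes g=f^N\otimes Y$. If $f$ has $E$-value $v$, then $g$ has $E$-value $v^N$.*

For $p$ odd and $k=1$, the exponent $N$ is optimal for every $j$ (Example 4.2).

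**Corollary B.**

1. *Let $G$ be a compact Lie group, let $X$ be a compact $G$-spectrum with $p^eX=0$, and let $v\colon S^\alpha\otimes X\to X$ be any self map. Suppose $X/v$ has a central self map $f$ of degree $\beta\in RU(G)$. Then $X/v^i$ has a self map $g$ of degree $N\beta$, with $1\le N\le p^{2e+1}i$ and $X/v\otimes g=f^N\otimes X/v^i$.*
2. *Let $X$ be a finite spectrum of type $n\ge1$ with a $v_n$-self map $v$. There is a constant $C$ such that every $X/v^i$ has a self map with $BP$-value $v_{n+1}^N$, where $1\le N\le Ci$.*
3. *For $p$ odd there is a constant $c$ such that $S/(p,v_1^i)$ has a $v_2^{p^n}$-self map whenever $i\le p^{n-c}$. For $p\ge7$ and $n\ge2$, it has one whenever $i\le(p-1)p^{n-2}+1$. In these ranges $\beta_{sp^n/i}$ survives for all $s\ge1$.*

Part 1 applies to suitable powers of the self maps of [BHLM] (Remark 6.2).

Next, condition (1) is sufficient up to a factor depending only on $p$, $n$ and $i_0$.

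**Theorem C.** *For each $n$ there is an integer $c=c(p,n)$ with the following property. If $i_0,\dots,i_n$ are positive integers with*
$$(i_k)_p\ge p^{c\,i_0}\,i_{k-1}\qquad(1\le k\le n),$$
*then a generalized Moore spectrum $S/(p^{i_0},v_1^{i_1},\dots,v_n^{i_n})$ exists.*

**Theorem D.** *For every prime $p$ and every $m$,*
$$\frac1{T(\log T)^m}\sum_{t\le T}\dim_{\mathbb F_p}(\pi_tS\otimes\mathbb F_p)\longrightarrow\infty\qquad(T\to\infty).$$

All of these rest on the following Frobenius over the sphere.

**Theorem E.** *Let $F^0A\leftarrow F^1A\leftarrow\cdots$ be a filtered $\mathbb E_2$-ring, and let $x\in\pi_*\mathrm{gr}^0A$ have even degree. Then, modulo $p^k$, the class $x^{p^{j+k}}$ lifts to $F^0A/F^{(p-1)p^j+1}A$.*

The obstruction to such a lift lies in a spectrum with cells in very negative dimensions, so it appears to involve high stable stems. We show that in a suitable universal example, truncated at weight exactly $(p-1)p^j$, all but one of these cells cancel. The obstruction is then an integer, and it can be computed with binomial coefficients.

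The unspecified constants above depend on choices of Hopkins–Smith self maps, and we do not make them explicit. We also do not obtain the sharp dependence on $i_0$ suggested by (1).

## 2. A Frobenius for filtered $\mathbb E_2$-rings

Let $\mathcal F$ be the category of complete, decreasingly $\mathbb Z$-filtered spectra, with the completed Day convolution. Write $A[a,b]=F^aA/F^{b+1}A$, and write $A(1)$ for the shift that raises weights by one.

The cofibre $C\tau$ of $\tau\colon S(-1)\to S$ is an $\mathbb E_\infty$-algebra. Its modules are the graded spectra, and $\mathrm{gr}=C\tau\otimes-$ [L2, §3.2]. The functor $\mathrm{gr}$ is symmetric monoidal and conservative, and it preserves limits and colimits. Our filtered rings are complete and have $\mathrm{gr}^w=0$ for $w<0$.

**Theorem 2.1.** *Let $j\ge0$, $k\ge1$, $w=(p-1)p^j$ and $N=p^{j+k}$. To each filtered $\mathbb E_2$-ring $A$ and each unit $u\in\pi_0\mathrm{gr}^0A$ one can assign a class*
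$$\mathrm{Fr}(u)\in\pi_0\big(A[0,w]/p^k\big)$$
*with the following properties.*

1. *It is natural in $A$.*
2. *Its image in $\pi_0(\mathrm{gr}^0A/p^k)$ is $u^N$.*
3. *If $u$ is the image of $\tilde u\in\pi_0F^0A$, then $\mathrm{Fr}(u)$ is the image of $\tilde u^N$.*

### The universal example

We regard $u$ as a trivialization of the associated graded of a line bundle, and we construct the universal such line bundle.

Let $D$ be the fibre of $\tau\colon S\to S(1)$. Then $\hom(D,A)=\mathrm{gr}^0A$ and $\mathrm{gr}D=S\oplus\Sigma^{-1}S(1)$. For $u\colon D\to A$, the two components of $\mathrm{gr}\,u$ are $u$ and $\pm d_1u\in\pi_{-1}\mathrm{gr}^1A$.

**Lemma 2.2.** *There are a filtered $\mathbb E_1$-ring $R$, a right $R$-module $L$, and a module equivalence $\mathrm{gr}R\simeq\mathrm{gr}L$, with the following properties.*

1. *$\mathrm{gr}R$ is the free $\mathbb E_1$-algebra on a class $\gamma\in\pi_{-1}\mathrm{gr}^1R$.*
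2. *A filtered $\mathbb E_1$-ring $A$ with a unit $u\in\pi_0\mathrm{gr}^0A$ determines, naturally, a map $R\to A$ and an equivalence $L\otimes_RA\simeq A$. These send $\gamma$ to $\pm u^{-1}d_1u$ and the generator of $\mathrm{gr}L$ to $u$.*

*Proof.* Let $\mathcal K$ be the category of triples $(X,X',\theta\colon D\otimes X\to X')$ in $\mathcal F$. Let $\mathcal P\subset\mathcal K$ consist of the triples for which the first component $\mathrm{gr}X\to\mathrm{gr}X'$ of $\mathrm{gr}\,\theta$ is an equivalence. It is presentable, and it is closed under limits, colimits and tensoring with $\mathcal F$.

The functor $(X,X',\theta)\mapsto X$ on $\mathcal P$ is conservative and $\mathcal F$-linear, and it preserves limits and colimits. Its left adjoint is $\mathcal F$-linear because $\mathcal F$ is generated by dualizable objects. By [L1, 4.8.5.8], it therefore identifies $\mathcal P$ with the category of left modules over an algebra $R$ in $\mathcal F$.

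The functor $(X,X',\theta)\mapsto X'$ is $\mathcal F$-linear and preserves colimits. It is thus $L\otimes_R-$ for a right module $L$. The natural equivalence $\mathrm{gr}X\simeq\mathrm{gr}X'$ gives $\mathrm{gr}R\simeq\mathrm{gr}L$.

For (1), pass to $C\tau$-modules. A $C\tau$-module in $\mathcal K$ is a pair of graded spectra with maps $\theta_0\colon X\to X'$ and $\theta_1\colon\Sigma^{-1}X(1)\to X'$. It lies in $\mathcal P$ exactly when $\theta_0$ is an equivalence. Indeed, the map required to be invertible is $C\tau\otimes C\tau$-linear, and $\theta_0$ is its base change along the nilpotent extension $C\tau\otimes C\tau\to C\tau$.

So a left $\mathrm{gr}R$-module is a graded spectrum $X$ with a map $\theta_0^{-1}\theta_1\colon\Sigma^{-1}X(1)\to X$. This description is linear over graded spectra and compatible with the forgetful functors, which proves (1).

For (2), let $\theta\colon D\otimes A\to A$ be left multiplication by $u$. Then $(A,A,\theta)$ is a right $A$-module in $\mathcal P$. This makes the right module $A$ into an $(R,A)$-bimodule, which is the same as an algebra map $R\to A$. By the definition of $L$, the module $L\otimes_RA$ is the second copy of $A$. The two formulas are read off from $\mathrm{gr}\,\theta$. The construction commutes with base change in $A$. ∎

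Let $U$ be the free $\mathbb E_2$-algebra in $\mathcal F$ on the $\mathbb E_1$-algebra $R$. Then $\mathrm{gr}U$ is the free $\mathbb E_2$-algebra on $\gamma$. Right modules over an $\mathbb E_2$-algebra form a monoidal category, and base change is monoidal [L1, §4.8.5]. Put
$$L_N=(L\otimes_RU)^{\otimes_UN},\qquad\text{so that}\quad\mathrm{gr}L_N\simeq\mathrm{gr}U.$$
For a filtered $\mathbb E_2$-ring $A$ with a unit $u$, Lemma 2.2 gives a natural $\mathbb E_2$-map $U\to A$ and a natural map
$$\lambda_u\colon L_N\to L_N\otimes_UA\simeq A.$$
On associated gradeds, $\lambda_u$ is $u^N$ times the map $\mathrm{gr}U\to\mathrm{gr}A$.

### Its homology

Consider the cosimplicial ring $[n]\mapsto\mathbb Z_{(p)}[x_0^{\pm1},\dots,x_n^{\pm1}]$. Filter it by the powers of the ideal generated by the differences $x_a-x_b$, then complete and totalize. The result is a filtered $\mathbb E_\infty$-ring $B$ with $\mathrm{gr}^0B=\mathbb Z_{(p)}[x^{\pm1}]$.

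Write $x_i/x_{i-1}=1+y_i$. The summand of $B$ of homogeneous degree $d$ has normalized cochain complex
$$K_d^n=x_0^d\,y_1\cdots y_n\,\mathbb Z_{(p)}[[y_1,\dots,y_n]],$$
filtered by degree in the $y_i$. This is the cobar complex of the coalgebra in which $t=1+y$ is grouplike, with coefficients in the rank one comodule given by $t^d$.

We have $\mathrm{gr}B=\mathbb Z_{(p)}[x^{\pm1}]\otimes\mathrm{gr}K_0$. Here $\mathrm{gr}K_0$ is the cobar complex of $\mathbb Z_{(p)}[y]$ with $y$ primitive.

**Lemma 2.3.** *The composite $L_N\xrightarrow{\lambda_x}B\to K_N$ induces equivalences $H\mathbb Z_{(p)}\otimes L_N[a,b]\simeq K_N[a,b]$.*

*Proof.* We have $x^{-1}d_1x=\pm[y]$. So it suffices to show that the $\mathbb E_2$-map $H\mathbb Z_{(p)}\otimes\mathrm{gr}U\to\mathrm{gr}K_0$ sending $\gamma$ to $\pm[y]$ is an equivalence. Both sides are perfect in each weight, so we may check this modulo $p$.

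By Cohen's computation [Co], for $p$ odd,
$$H_*(\mathrm{gr}U;\mathbb F_p)=\bigotimes_{a\ge0}\Lambda[\xi^a\gamma]\otimes\mathbb F_p[\beta\xi^{a+1}\gamma].$$
For $p=2$ it is $\bigotimes_{a\ge0}\mathbb F_2[\xi^a\gamma]$. Here $\xi$ is the top $\mathbb E_2$-operation and $\beta$ is the Bockstein. By the Thom isomorphism, this is a regrading of $H_*\Omega^2S^3$.

The mod $p$ cohomology of $\mathrm{gr}K_0$ is the cohomology of the additive group. It has the same description, with $h_a=[y^{p^a}]$ in place of $\xi^a\gamma$.

On a class of degree $-1$ in an $\mathbb E_\infty$-algebra, $\xi$ is a unit multiple of $Q^0$. On the totalization of a cosimplicial commutative $\mathbb F_p$-algebra, $Q^0$ is induced by the Frobenius ([Pr]; see also [Ma, §11]). Hence $\xi^a\gamma$ maps to a unit multiple of $h_a$. The map also respects products and Bocksteins, so it is an isomorphism. ∎

**Proposition 2.4.** *For $w=(p-1)p^j$ and $N=p^{j+k}$ we have $L_N[1,w]\simeq S^{-1}$. The boundary map $S=\mathrm{gr}^0L_N\to\Sigma L_N[1,w]$ is divisible by $p^k$.*

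*Proof.* We first compute the cohomology of $K_N[0,w]/p$. Modulo $p$ we have $t^N=1+y^N$, and $w<p^{j+1}\le N$. So $K_N[0,w]/p$ is the weight $\le w$ quotient of the cobar complex, with trivial coefficients, of the filtered coalgebra $\Gamma=\mathbb F_p[y]/y^{p^{j+1}}$.

For $0\le a\le j$ let
$$\Gamma_a=\operatorname{span}\{t^{ip^a}:0\le i<p\}=\operatorname{span}\{y^{ip^a}:0\le i<p\}.$$
Multiplication $\Gamma_0\otimes\dots\otimes\Gamma_j\to\Gamma$ is an isomorphism of filtered coalgebras. Hence the cobar complex of $\Gamma$ is filtered equivalent to the tensor product of the cobar complexes of the $\Gamma_a$.

The dual of $\mathrm{gr}\,\Gamma_a$ is a truncated polynomial algebra of height $p$ on a generator of weight $p^a$. Its cohomology has one class in each degree. The class in degree $2m$ has weight $mp^{a+1}$, and the class in degree $2m+1$ has weight $mp^{a+1}+p^a$.

On the other hand, $\Gamma_a$ is spanned by grouplike elements, so its own cohomology is $\mathbb F_p$ in degree zero. In the spectral sequence of the filtration, the class in degree $2m+1$ must therefore kill the class in degree $2m+2$. Thus the cobar complex of $\Gamma_a$ is filtered equivalent to $\mathbb F_p\oplus\bigoplus_{m\ge0}E_{a,m}$. Here $E_{a,m}$ is an acyclic complex on two generators, of degrees $2m+1$ and $2m+2$ and of weights
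$$mp^{a+1}+p^a\quad\text{and}\quad(m+1)p^{a+1}.$$

The cobar complex of $\Gamma$ is therefore filtered equivalent to
$$\mathbb F_p\oplus\bigoplus_{a\le j}\bigoplus_{m\ge0}E_{a,m}\otimes Z_a,$$
where $Z_a$ is the tensor product of the factors with index greater than $a$. All weights of $Z_a$ are divisible by $p^{a+1}$. Now pass to weights $\le w$.

- Suppose $a<j$, so that $p^{a+1}$ divides $w$. Filtering by the weight in $Z_a$ gives copies of $E_{a,m}$ whose weights are shifted by multiples of $p^{a+1}$. In each copy, both generators are kept or both are discarded. These summands therefore remain acyclic.
- Suppose $a=j$. Then $Z_j=\mathbb F_p$. Since $p^j\le w<p^{j+1}$, only the generator of degree $1$ is kept.

By Lemma 2.3, the finite spectrum $L_N[1,w]$ has one-dimensional mod $p$ homology, concentrated in degree $-1$. So it is $S^{-1}$, and $\pi_{-1}L_N[1,w]=H^1(K_N[1,w])$.

Under this identification, the boundary map is, up to sign, the class of the cocycle
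$$x_1^N-x_0^N=x_0^N\sum_{i=1}^w\binom Niy_1^i.$$
Every coefficient is divisible by $p^k$, because $i<p^{j+1}$. The complex is torsion free, so this cocycle is $p^k$ times a cocycle. ∎

*Proof of Theorem 2.1.* By Proposition 2.4, the generator of $\pi_0(\mathrm{gr}^0L_N/p^k)$ lifts to a class $\omega\in\pi_0(L_N[0,w]/p^k)$. Fix one such class and put $\mathrm{Fr}(u)=\lambda_u(\omega)$. Properties (1) and (2) are immediate.

In (3), $\tilde u$ is a unit because $A$ is complete. Regard $F^0A$ as a filtered $\mathbb E_2$-ring concentrated in weight zero. In that ring $\mathrm{Fr}(\tilde u)=\tilde u^N$ by (2). Now apply (1) to the map $F^0A\to A$. ∎

### Classes that are not units

To treat an arbitrary class $x$, we take the coefficient of $z^N$ in $\mathrm{Fr}(1+xz)$. The next lemma supplies the variable $z$.

**Lemma 2.5.** *Let $\ell$ be an even object of a tensor category, and let $N\ge1$. There are an $\mathbb E_2$-algebra $Z$ and maps $z\colon\ell^{-1}\to Z$ and $\rho\colon Z\to\ell^{-N}$ such that $z^{N+1}=0$, $\rho z^N=\mathrm{id}$, and $\rho z^i=0$ for $i<N$.*

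*Proof.* Let $Z$ be the free graded $\mathbb E_2$-algebra on $\ell^{-1}$ in degree one, truncated above degree $N$. Its degree $N$ part is the homotopy orbits of $\ell^{-N}$ under the braid group $\mathrm{Br}_N$. It suffices to show that this action is trivial.

The action is classified by $B\mathrm{Br}_N\to\Omega^2S^2\to\mathrm{Pic}(\mathcal C)$. The second map is the double looping of the map $S^2\to B^2\mathrm{Pic}(\mathcal C)$ given by $\ell^{-1}$. The composite of the latter with the Hopf map is the swap, so it is null. Since $\Omega^2S^3\to\Omega^2_0S^2$ is an equivalence, $\Omega^2S^2\to\mathrm{Pic}(\mathcal C)$ is null on each component. ∎

*Proof of Theorem E.* We may complete $A$. Take $\ell=S^{|x|}$ and $N=p^{j+k}$. The element $1+xz$ is a unit in $\pi_0\mathrm{gr}^0(A\otimes Z)$, and $\rho\,\mathrm{Fr}(1+xz)$ is the required lift. ∎

## 3. Levels and Adams filtrations

The material in this section is standard. We record it in the form we need.

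Fix $V\in\mathcal C$, and let $Q=V\otimes V^\vee$ be its endomorphism algebra. Let $\iota\colon J\to\mathbf 1$ be the fibre of the unit of $Q$, and let $T_r$ be the cofibre of $\iota^{\otimes r}$. Then $T_r$ is an iterated extension of the objects $Q\otimes J^{\otimes i}$ for $0\le i<r$. Also $T_r\simeq\mathrm{Tot}_{r-1}Q^{\otimes\bullet+1}$ [MNN, §2].

A map $h\colon X\to Y$ is a *$V$-ghost* if $V\otimes h=0$. By duality, this holds exactly when $h$ factors through $\iota\otimes Y$. In particular $\iota$ is a ghost. We say $h$ has *$V$-depth at least $s$* if it factors through $\iota^{\otimes s}\otimes Y$, or equivalently if it becomes zero in $T_s\otimes Y$.

**Lemma 3.1.** *The following are equivalent: $\operatorname{lev}_V(Y)\le r$; $\iota^{\otimes r}\otimes Y=0$; the map $Y\to T_r\otimes Y$ has a retraction. Level is subadditive in cofibre sequences. A map of depth at least $s$ is zero if its source or its target has level at most $s$.*

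*Proof.* If $\iota^{\otimes a}$ kills $Y'$ and $\iota^{\otimes b}$ kills $Y''$, then $\iota^{\otimes(a+b)}$ kills any extension of the two. Since $\iota$ kills $V$, the first condition implies the second. The second implies the third, and the third implies the first by the description of $T_r$. Subadditivity follows.

A map $X\to Y$ of depth at least $s$ is adjoint to a map $\mathbf 1\to Y\otimes X^\vee$ that factors through $\iota^{\otimes s}\otimes Y\otimes X^\vee$. This proves the last claim, because $X^\vee$ is a retract of $X^\vee\otimes X\otimes X^\vee$. ∎

Call a cofibre sequence *$V$-split* if its boundary map is a $V$-ghost. Let $\mathcal D_V$ be the category of functors $\mathcal C^{op}\to\mathrm{Sp}$ that preserve zero and send $V$-split sequences to fibre sequences. This is the deformation of Patchkoria and Pstrągowski [PP], as used by Burklund [B2, §4].

**Lemma 3.2.** *The category $\mathcal D_V$ is stable and presentably symmetric monoidal. There are symmetric monoidal functors*
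$$\operatorname{Ind}\mathcal C\xrightarrow{\ \nu\ }\mathcal D_V\xrightarrow{\ \mathrm{re}\ }\operatorname{Ind}\mathcal C$$
*whose composite is the identity, with the following properties.*

1. *The functor $\nu$ is additive and preserves $V$-split cofibre sequences in $\mathcal C$. The objects $\nu X$ for $X\in\mathcal C$ are compact generators.*
2. *The functor $\mathrm{re}$ is a left adjoint.*
3. *For $X\in\mathcal C$ and $P\in\operatorname{Ind}\mathcal C$, the map $\hom(\nu X,\nu(V\otimes P))\to\hom(X,V\otimes P)$ is the connective cover.*

*Proof.* The $V$-split sequences are closed under tensoring with objects. So $\mathcal D_V$ is a symmetric monoidal localization of presheaves of spectra under Day convolution, and it is closed under colimits. Let $\nu$ be the localized Yoneda functor, extended by filtered colimits. Let $\mathrm{re}$ be the further localization at all cofibre sequences. This gives (1) and (2).

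Objects of $\mathcal D_V$ are additive functors. By the additive Yoneda lemma, $\nu Y$ is therefore the localization of $\tau_{\ge0}\hom(-,Y)$. For $Y=V\otimes P$ this presheaf is already local, since ghosts into $Y$ vanish. This gives (3). ∎

For $X\in\operatorname{Ind}\mathcal C$, define a complete filtered spectrum $A(X)$ by
$$F^wA(X)=\mathrm{Tot}\,\tau_{\ge w}\hom(\mathbf 1,Q^{\otimes\bullet+1}\otimes X)\qquad(w\ge0).$$
Then $\pi_0\mathrm{gr}^0A(X)$ is the equalizer of $[\mathbf 1,Q\otimes X]\rightrightarrows[\mathbf 1,Q\otimes Q\otimes X]$.

**Lemma 3.3.** *The functor $A$ is lax symmetric monoidal. The maps $[\mathbf 1,X]\to\pi_0F^0A(X)$ and $\pi_0\mathrm{gr}^0A(X)\to[\mathbf 1,Q\otimes X]$ respect products.*

*Proof.* Connective presheaves are closed under Day convolution, so $X\mapsto(\tau_{\ge w}\hom(-,X))_w$ is lax symmetric monoidal. Its localization in $\mathcal D_V$ is $(\Sigma^w\nu\Sigma^{-w}X)_w$.

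Next apply Bousfield localization at $\nu Q$, which is lax symmetric monoidal. Since $\nu Q$ is a dualizable algebra, this localization is $M\mapsto\widehat M=\mathrm{Tot}(\nu Q^{\otimes\bullet+1}\otimes M)$ [MNN, §2]. Finally apply $\hom(\mathbf 1,-)$. By Lemma 3.2(3) the result is $A(X)$.

The first map respects products by construction. For the second, the two relevant pairings $\widehat M\otimes\widehat{M'}\to\nu Q\otimes M\otimes M'$ agree, because they agree on $M\otimes M'$ and the target is local. ∎

## 4. Proof of Theorem A

Let $f\colon\ell\otimes V\to V$ be central, with adjoint $x\colon\ell\to Q$. Centrality says that $x\otimes1=1\otimes x$ in $[\ell,Q\otimes Q]$. Having $E$-value $v$ says that $1\otimes x=v\otimes1$ in $[\ell,E\otimes Q]$.

**Proposition 4.1.** *Let $1\le r\le(p-1)p^j+1$ and $N=p^{j+k}$. There is a map $\phi\colon\ell^N\to T_r/p^k$ such that:*

1. *$1\otimes\phi=x^N\otimes1$ in $[\ell^N,Q\otimes T_r/p^k]$;*
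2. *whenever $f$ has $E$-value $v$, we have $1\otimes\phi=v^N\otimes1$ in $[\ell^N,E\otimes T_r/p^k]$.*

*Proof.* We may assume $r=(p-1)p^j+1$. Take $Z$ from Lemma 2.5. Then $A(Z)$ is a filtered $\mathbb E_2$-ring by Lemma 3.3. By centrality, $u=1+xz$ lies in $\pi_0\mathrm{gr}^0A(Z)$. It is a unit because $xz$ is nilpotent. We obtain a class
$$\rho\,\mathrm{Fr}(u)\in\pi_0\big(A(\ell^{-N})[0,r-1]/p^k\big)$$
that reduces to $x^N$ in weight zero.

Define $A_s(X)$ like $A(X)$, but with $\mathrm{Tot}_{s-1}$ in place of $\mathrm{Tot}$. There are natural maps $A(X)\to A_s(X)$ and $F^0A_s(X)\to\hom(\mathbf 1,T_s\otimes X)$. The spectrum $F^rA_s(X)$ is $(r-s+1)$-connective. So
$$\pi_0(F^0A_s(X)/p^k)\to\pi_0(A_s(X)[0,r-1]/p^k)$$
is bijective for $s=r$ and surjective for $s=r+1$. We thus get a natural map
$$\pi_0(A(X)[0,r-1]/p^k)\to[\mathbf 1,T_r\otimes X/p^k]$$
whose values lift to $T_{r+1}\otimes X/p^k$. Let $\phi$ be the image of $\rho\,\mathrm{Fr}(u)$. Its projection to $T_1/p^k=Q/p^k$ is $x^N$.

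For (1), compare two maps $T_r\to Q\otimes T_r$. One inserts the unit of $Q$. The other projects to $Q$ and inserts the unit of $T_r$. They agree on $\mathbf 1$, so their difference factors through $\Sigma J^{\otimes r}$. After precomposition with $T_{r+1}\to T_r$, the difference factors through the ghost $\Sigma J^{\otimes(r+1)}\to\Sigma J^{\otimes r}$. It is then zero, because the target has level at most one. Since $\phi$ lifts to $T_{r+1}/p^k$, this proves (1).

For (2), use the $\mathbb E_2$-map $Z\to E\otimes Z$. The image of $u$ in $\pi_0\mathrm{gr}^0A(E\otimes Z)$ lifts to $1+vz\in\pi_0F^0A(E\otimes Z)$. By Theorem 2.1, $\mathrm{Fr}(u)$ maps to $(1+vz)^N$. Applying $\rho$ gives $v^N$. ∎

*Proof of Theorem A.* Take $r=(p-1)p^j+1$. By hypothesis, $Y\to T_r/p^k\otimes Y$ has a retraction $\mu$. Put $g=\mu\circ(\phi\otimes Y)$.

By Proposition 4.1(1), the composite of $g$ with $Y\to Q\otimes Y$ is $x^N\otimes Y$. This is adjoint to the equation $V\otimes g=f^N\otimes Y$. In the same way, part (2) gives the $E$-value of $g$. ∎

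**Example 4.2 (sharpness).** Let $p$ be odd, let $G=S^1$, and let $\lambda$ be the standard character. Take $V=G_+$ and $\ell=S^{\lambda-2}$, and let $f$ be the untwisting equivalence. It is central: the two untwistings on $(G\times G)_+$ differ by a unit of degree one in $\pi^0(S^1_+)=\mathbb Z_{(p)}$.

Let $r=(p-1)p^j+1$ and $Y=S(r\lambda)_+/p$. Then $pY=0$ and $\operatorname{lev}_V(Y)\le r$. Any $g$ with $V\otimes g=f^N\otimes Y$ is an equivalence. Passing to orbits gives
$$(\mathbb{CP}^{r-1})^{N(\lambda-2)}/p\simeq\mathbb{CP}^{r-1}_+/p.$$
The operations $P^i$ on the Thom class then force $\binom Ni\equiv0\pmod p$ for $1\le i\le p^j$. So $p^{j+1}$ divides $N$, and the exponent in Theorem A is the least possible.

## 5. The level of the cofibre

To apply Theorem A at successive heights, we must bound the level of $Y/g$ with respect to $V/f$. If $Y$ has level $r$, the obvious bound has order $rN$. We need one of order $r+N$.

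We begin with two elementary lemmas. Results like the first go back to Oka [O1]; see also [HSt, §4].

**Lemma 5.1.** *If $f$ is central and $mV=0$, then $f^m\otimes V/f^m=0$.*

*Proof.* Let $\mathcal E$ be the stable category of pairs $(X,b\colon\ell\otimes X\to X)$, with the endofunctor $\sigma(X,b)=(\ell\otimes X,\ell\otimes b)$. The structure maps form a natural transformation $b\colon\sigma\to\mathrm{id}$ with $b_{\sigma X}=\sigma b_X$. So $b$ is central in the graded ring $\bigoplus_{n\ge0}[\sigma^nX,X]_{\mathcal E}$. The functor $\Psi(X,b)=X/b^m$ sends the morphism $b^m$ to zero.

Take $X=V\otimes V$ and $b=V\otimes f$. Since $\ell$ is even, $f\otimes V$ defines a morphism $a\colon\sigma X\to X$ in $\mathcal E$. Up to an equivalence of its source, $\Psi(a^m)$ is $f^m\otimes V/f^m$. By centrality, $\epsilon=a-b$ has zero underlying map.

There is a fibre sequence
$$\hom_{\mathcal E}(X',X)\to\hom(X',X)\to\hom(\ell\otimes X',X).$$
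It shows that $\epsilon^2=0$ and $m\epsilon=0$. Hence $a^m=b^m+mb^{m-1}\epsilon=b^m$, and so $\Psi(a^m)=0$. ∎

**Lemma 5.2.** *Let $\kappa\colon K\to\mathbf 1$ be a map, and consider objects $Y$ with $\kappa\otimes Y=0$. For any retraction $\mu\colon\operatorname{cof}(\kappa)\otimes Y\to Y$, the composite*
$$\operatorname{cof}(\kappa^{\otimes2})\otimes Y\to\operatorname{cof}(\kappa)\otimes Y\xrightarrow{\ \mu\ }Y$$
*is independent of $\mu$ and natural in $Y$.*

*Proof.* Let $h\colon Y\to Y'$ be a map, and choose retractions $\mu$ and $\mu'$. The difference $h\mu-\mu'(1\otimes h)$ vanishes on $Y$, so it factors through $\Sigma K\otimes Y$. After precomposition it factors through $\Sigma K^{\otimes2}\otimes Y\to\Sigma K\otimes Y$, which is zero. ∎

Let $\mathcal Y_V(r,e)$ be the class of objects $Y$ with $\operatorname{lev}_V(Y)\le r$ and $p^eY=0$. Apply Lemma 5.2 to $\iota^{\otimes r}$ and to $p^e$. On this class we obtain a canonical natural retraction
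$$\mu_Y\colon T_{2r}/p^{2e}\otimes Y\to Y.$$
It is preserved by exact symmetric monoidal functors.

**Proposition 5.3.** *Let $f\colon\ell\otimes V\to V$ be central with cofibre $W$, and suppose $W\otimes f=0$. Let $r,e,n\ge1$ satisfy $(n)_p\ge2rp^{2e}$. Then there are maps $g_Y\colon\ell^n\otimes Y\to Y$, for $Y\in\mathcal Y_V(r,e)$, with the following properties.*

1. *They are natural in $Y$.*
2. *If $f$ has $E$-value $v$, then $g_Y$ has $E$-value $v^n$.*
3. *$\operatorname{lev}_W(Y/g_Y)\le2n$.*
4. *$g_Y$ has $W$-depth at least $n/2$.*

*Proof.* Let $\tilde{\mathcal C}$ be the category of compact objects of $\mathcal D_W$. It is a tensor category. We construct the self maps there and then realize.

*Step 1: lifting $f$.* Let $\varsigma=\Sigma^{-1}\nu(\Sigma\mathbf 1)$. It is even, since the swap on each of its two factors is $-1$.

For a $W$-ghost $h\colon X\to X'$, the sequence $X'\to X'/h\to\Sigma X$ is $W$-split. Applying $\nu$ gives a map $\tilde h\colon\varsigma\otimes\nu X\to\nu X'$ with cofibre $\nu(X'/h)$ and realization $h$. The map $\tilde h$ depends only on the homotopy class of $h$, and its construction commutes with tensoring with objects.

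Put $\tilde\ell=\varsigma\otimes\nu\ell$. Then $\tilde f\colon\tilde\ell\otimes\nu V\to\nu V$ is central, and its cofibre is $\nu W$.

*Step 2: the self maps.* Let $\tilde J$ and $\tilde T_s$ be the objects of Section 3 formed from $\nu V$. Put $N=(n)_p$. Proposition 4.1, applied to $\tilde f$ with $k=2e$, gives a map $\tilde\phi\colon\tilde\ell^N\to\tilde T_{2r}/p^{2e}$. Let $\phi=\mathrm{re}\,\tilde\phi$, and define
$$g_Y=\big(\mu_Y\circ(\phi\otimes Y)\big)^{n/N}.$$
These maps are natural, which is (1).

For (2), let $\tilde E$ be the image of $E$ under the right adjoint of $\mathrm{re}$. It is an $\mathbb E_2$-algebra, and $[P,\tilde E\otimes P']=[\mathrm{re}P,E\otimes\mathrm{re}P']$ for $P,P'\in\tilde{\mathcal C}$. So Proposition 4.1(2) for $\tilde\phi$ and $\tilde E$ gives the same property for $\phi$ and $E$. This proves (2).

Now let $\tilde Y=\tilde T_r\otimes\nu Y$, which lies in $\mathcal Y_{\nu V}(r,e)$. The same formula, using $\tilde\phi$, defines $\tilde g\colon\tilde\ell^n\otimes\tilde Y\to\tilde Y$. It satisfies
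$$\nu V\otimes\tilde g=\tilde f^n\otimes\tilde Y,\qquad\mathrm{re}\,\tilde g=g_{T_r\otimes Y}.$$
By naturality, $g_Y$ is a direct summand of $g_{T_r\otimes Y}$. So it suffices to prove (3) and (4) for $\tilde g$, with respect to $\nu W$.

*Step 3: a vanishing range.* Let $\mathcal A_{\le b}$ be the closure under extensions and retracts of the objects $\Sigma^i\nu X$ with $X\in\mathcal C$ and $i\le b$. Define $\mathcal A_{\ge a}$ likewise. Define $\mathcal I_{\ge a}$ in the same way from the objects $\Sigma^i\nu(W\otimes X)$ with $i\ge a$. The indices add under tensor products, and $\mathcal I_{\ge a}\otimes\mathcal A_{\ge a'}\subset\mathcal I_{\ge a+a'}$. By Lemma 3.2(3),
$$[\mathcal A_{\le b},\mathcal I_{\ge a}]=0\quad\text{for }b<a.\tag{2}$$

The object $\tilde J$ is an extension of $\mathbf 1$ and $\Sigma^{-1}\nu Q$. So $\tilde J\in\mathcal A_{\ge-1}\cap\mathcal A_{\le0}$, and $\tilde Y\in\mathcal A_{\ge-r}\cap\mathcal A_{\le0}$.

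Let $J'$ and $T'_s$ be the objects of Section 3 formed from $\nu W$. The cofibre sequence starting with $\mathbf 1\to W\otimes W^\vee$ is $W$-split. Hence $J'$ has the form $\Sigma^{-1}\nu X$, and so does $\tilde\ell$.

*Step 4: the estimates.* Let $\tilde C$ be the cofibre of $\tilde g$. It lies in $\mathcal A_{\le0}$. The object $\nu V\otimes\tilde C\simeq(\nu V/\tilde f^n)\otimes\tilde Y$ is an extension of the objects $\tilde\ell^i\otimes\nu W\otimes\tilde Y$ for $0\le i<n$. So it lies in $\mathcal I_{\ge1-n-r}$.

Since $\operatorname{lev}_{\nu V}(\tilde C)\le2r$, the object $\tilde C$ is a retract of $\tilde T_{2r}\otimes\tilde C$. The latter is an extension of the objects $\tilde J^{\otimes i}\otimes\nu Q\otimes\tilde C$ for $i<2r$. Therefore $\tilde C\in\mathcal I_{\ge1-n-3r}$.

For $s=n+3r$, the map $J'^{\otimes s}\otimes\tilde C\to\tilde C$ has source in $\mathcal A_{\le-s}$, so it vanishes by (2). Thus $\operatorname{lev}_{\nu W}(\tilde C)\le n+3r$.

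Similarly, $\tilde\ell^n\otimes\tilde Y\in\mathcal A_{\le-n}$ and $T'_{n-r}\otimes\tilde Y\in\mathcal I_{\ge1-n}$. By (2), $\tilde g$ has depth at least $n-r$. Since $n\ge8r$, both (3) and (4) follow. ∎

## 6. Periods and generalized Moore spectra

**Lemma 6.1.** *A finite spectrum $V$ of type $n\ge1$ has a central self map $f$ with $V/f\otimes f=0$ and with $BP$-value $v_n^m$, where $m$ is a power of $p$.*

*Proof.* By [HS, Theorem 9], there is a self map $f$ with $K(n)_*f=v_n^m$ for some power $m$ of $p$, and with $K(i)_*f=0$ for finite $i\ne n$. Let $x$ be its adjoint. Consider
$$f\otimes V-V\otimes f\in\pi_*\mathrm{End}(V\otimes V),\qquad x-v_n^m\in BP_*\mathrm{End}(V).$$
Both elements have nilpotent image in $K(i)$-homology for $0\le i\le\infty$. So they are nilpotent, by the nilpotence theorem [HS, Theorem 3].

Each is a difference $a-b$ of commuting elements in a ring killed by a power of $p$. Hence $a^{p^t}=b^{p^t}$ for large $t$. Replace $f$ by $f^{p^t}$, and then apply Lemma 5.1. ∎

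**Remark 6.2.** Let $G$ be finite, and let $V$ be a compact $G$-spectrum killed by a power of $p$. Suppose $f$ is a self map of degree in $RU(G)$ such that each $\Phi^Hf$ is a $v_n$-self map, the identity, or nilpotent. The maps of [BHLM, Theorem 1.10] are of this kind.

After passing to a power of $f$, the difference $f\otimes V-V\otimes f$ is nilpotent on all geometric fixed points. Its telescope is then zero, so it is nilpotent. As above, a further power of $f$ is central.

*Proof of Corollary B.* Let $V=X/v$ and $Y=X/v^i$. Then $\operatorname{lev}_V(Y)\le i$. If $p^eX=0$, then $p^{2e}Y=0$. Apply Theorem A with $k=2e$ and with $j$ minimal such that $p^j\ge i$. This proves (1).

Taking $f$ from Lemma 6.1 proves (2). The case $X=S/p$ gives the first range in (3).

For the explicit range, let $p\ge7$, $q=2p-2$ and $V=S/(p,v_1)$. We use these classical facts [To, O2]:

- $V$ is a homotopy commutative and associative ring spectrum;
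- $v_2\in BP_*V$ lifts to $\pi_*V$;
- $p$ kills every $S/(p,v_1^i)$.

By Theorem A with $k=1$, it suffices to show that multiplication by $v_2^p$ is central. That is, we need $\epsilon^p=0$, where $\epsilon=v_2\otimes1-1\otimes v_2\in\pi_{(p+1)q}(V\otimes V)$.

The comodule $BP_*(V\otimes V)$ is an extension of copies of $BP_*/(p,v_1)$ in degrees $0,1,q+1,q+2$. So its Adams–Novikov term $E_2^{s,t}$ vanishes unless $t\equiv0,1,2\pmod q$. By the standard vanishing line [Ra], it also vanishes for $t<pq\lfloor s/2\rfloor$.

The class $\epsilon$ has positive filtration. By the congruence, $\epsilon^3$ has filtration at least $q$, so $\epsilon^p$ has filtration at least $2q$. A nonzero class of such filtration lies in a stem at least $q(pq-2)-1$. This exceeds $p(p+1)q$, so $\epsilon^p=0$.

Finally, compose the $s$-th iterate of the self map with the inclusion of the bottom cell and the projection to the top cell. The result is detected by $\beta_{sp^n/i}$, which is nonzero by [MRW]. ∎

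*Proof of Theorem C.* Put $V_1=S/p$. Given $V_k$ of type $k$, use Lemma 6.1 to choose $f_k$ with $BP$-value $v_k^{m_k}$, and put $V_{k+1}=V_k/f_k$. These choices are made once and for all. Choose $c$ such that
$$p^c\ge4m_k\,p^{2^{k+1}}\qquad(1\le k\le n).$$

Let $\mathbf i=(i_0,\dots,i_n)$ satisfy the hypothesis, and put $e_k=2^ki_0$. For $1\le k\le n+1$ we construct spectra $M_k(\mathbf i)$ with
$$BP_*M_k(\mathbf i)=BP_*/(p^{i_0},\dots,v_{k-1}^{i_{k-1}}),\qquad M_k(\mathbf i)\in\mathcal Y_{V_k}(2i_{k-1},e_k).\tag{3}$$
Start with $M_1(\mathbf i)=S/p^{i_0}$.

Suppose $M_k(\mathbf i)$ has been constructed, where $k\le n$. By the choice of $c$, the number $i_k/m_k$ is an integer and $(i_k/m_k)_p\ge4i_{k-1}p^{2e_k}$. So Proposition 5.3 gives a natural self map $g_{k,\mathbf i}$ on $\mathcal Y_{V_k}(2i_{k-1},e_k)$ with $BP$-value $v_k^{i_k}$.

Let $M_{k+1}(\mathbf i)$ be its cofibre on $M_k(\mathbf i)$. This has the required $BP$-homology, and it is killed by $p^{2e_k}=p^{e_{k+1}}$. By Proposition 5.3(3), its $V_{k+1}$-level is at most $2i_k$. So (3) holds for $k+1$. The spectrum we want is $M_{n+1}(\mathbf i)$. ∎

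## 7. Proof of Theorem D

We show that a single generalized Moore spectrum, with a fixed number of cells, has a large Hurewicz image.

Fix $n\ge1$. Keep the notation of the last proof, and put $C=p^c$. Call a sequence $\mathbf a=(a_0,\dots,a_n)$ of positive integers *admissible* if $a_0=1$ and $(a_k)_p\ge Ca_{k-1}$ for all $k\ge1$.

Let $I=p^b$, and consider the admissible sequence $\mathbf i=(1,CI,C^2I,\dots,C^nI)$. Put $M=M_{n+1}(\mathbf i)$.

**Lemma 7.1.** *If $\mathbf a$ is admissible and $a_n\le I$, then the monomial $v_1^{i_1-a_1}\cdots v_n^{i_n-a_n}\in BP_*M$ lies in the image of $\pi_*M$.*

*Proof.* We suppress suspensions. We construct maps $\psi_k\colon M_k(\mathbf a)\to M_k(\mathbf i)$ that send $1$ to $\prod_{1\le l<k}v_l^{i_l-a_l}$ in $BP$-homology. Start with $\psi_1=\mathrm{id}_{S/p}$.

Suppose $\psi_k$ is given. Write $g=g_{k,\mathbf a}$ and $g'=g_{k,\mathbf i}$. Since $a_{k-1}\le i_{k-1}$, the map $g'$ is also defined on $M_k(\mathbf a)$. By Proposition 5.3(4), its $V_{k+1}$-depth is at least
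$$i_k/2m_k\ge2I\ge2a_k.$$
By (3), $M_{k+1}(\mathbf a)$ has $V_{k+1}$-level at most $2a_k$. So Lemma 3.1 shows that the composite
$$\Sigma^{-1}M_{k+1}(\mathbf a)\to M_k(\mathbf a)\xrightarrow{\ g'\ }M_k(\mathbf a)$$
is zero.

Hence $g'=hg$ for some $h$. The map $h$ induces multiplication by $v_k^{i_k-a_k}$, because $v_k$ is a nonzerodivisor on $BP_*M_k(\mathbf a)$. By naturality of $g'$,
$$(\psi_kh)\,g=\psi_k\,g'=g'\,\psi_k.$$
So $\psi_kh$ extends to a map of cofibres $\psi_{k+1}\colon M_{k+1}(\mathbf a)\to M_{k+1}(\mathbf i)$, which has the required effect on $1$.

Finally, restrict $\psi_{n+1}$ to the bottom cell. ∎

We now count these monomials. Let $P_k(b)$ be the number of admissible sequences $(a_0,\dots,a_k)$ with $a_k\le p^b$. Then $P_1(b)=p^{b-c}$ for $b\ge c$. Sorting by the $p$-adic valuation $s$ of $a_k$ gives
$$P_k(b)\ge\sum_{c\le s<b}(p-1)p^{b-s-1}P_{k-1}(s-c).$$
By induction on $k$, there is $\varepsilon>0$ such that $P_n(b)\ge\varepsilon p^bb^{n-1}$ for all large $b$.

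The monomials of Lemma 7.1 are distinct basis elements of the $\mathbb F_p$-vector space $BP_*M$. Their degrees are at most $\kappa p^b$, where $\kappa=\sum_{k=1}^nC^k|v_k|$ is independent of $b$.

Write $\operatorname{rk}$ for the minimal number of generators of a finitely generated $\mathbb Z_{(p)}$-module. It does not increase on subquotients, and it is subadditive in exact sequences. The spectrum $M$ has $2^{n+1}$ cells, all of nonnegative dimension. Therefore
$$\varepsilon p^bb^{n-1}\le\sum_{t\le\kappa p^b}\operatorname{rk}\pi_tM\le2^{n+1}\sum_{t\le\kappa p^b}\operatorname{rk}\pi_tS.$$

Given a large $T$, take $b$ maximal with $\kappa p^b\le T$. We obtain
$$\sum_{t\le T}\operatorname{rk}\pi_tS\ge\varepsilon'\,T(\log T)^{n-1},$$
where $\varepsilon'>0$ does not depend on $T$. Taking $n\ge m+2$ proves Theorem D. ∎

## References

- [BHZ] W. Balderrama, Y. Hou, S. Zhang, *Equivariant $v_{1,\vec0}$-self maps*, arXiv:2503.15852.
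- [BM] M. Basterra, M. Mandell, *The multiplication on BP*, J. Topol. 6 (2013).
- [B1] R. Burklund, *How big are the stable homotopy groups of spheres?*, with an appendix joint with A. Senger, arXiv:2203.00670.
- [B2] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.
- [BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- [BHLM] R. Burklund, M. Hausmann, I. Levy, L. Meier, *Periodicity in G-spectra*, arXiv:2612.04707.
- [Co] F. Cohen, *The homology of $\mathcal C_{n+1}$-spaces*, in Lecture Notes in Math. 533, 1976.
- [HW] J. Hong, X. Wang, *The secondary periodic element $\beta_{p^2/p^2-1}$ and its applications*, arXiv:1402.6074.
- [HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
- [HSt] M. Hovey, N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).
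- [Li] J. Lin, *Split ring spectra and second periodicity families in stable homotopy of spheres*, Topology 29 (1990).
- [L1] J. Lurie, *Higher Algebra*, 2017.
- [L2] J. Lurie, *Rotation invariance in algebraic K-theory*, 2015.
- [MNN] A. Mathew, N. Naumann, J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017).
- [Ma] J. P. May, *A general algebraic approach to Steenrod operations*, in Lecture Notes in Math. 168, 1970.
- [MRW] H. Miller, D. Ravenel, W. S. Wilson, *Periodic phenomena in the Adams–Novikov spectral sequence*, Ann. of Math. 106 (1977).
- [O1] S. Oka, *Small ring spectra and p-rank of the stable homotopy of spheres*, Contemp. Math. 19 (1983).
- [O2] S. Oka, *Multiplicative structure of finite ring spectra and stable homotopy of spheres*, in Lecture Notes in Math. 1051, 1984.
- [PP] I. Patchkoria, P. Pstrągowski, *Adams spectral sequences and Franke's algebraicity conjecture*, arXiv:2110.03669.
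- [Pr] S. Priddy, *Mod p right derived functor algebras of the symmetric algebra functor*, J. Pure Appl. Algebra 3 (1973).
- [Ra] D. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS Chelsea, 2004.
- [To] H. Toda, *Algebra of stable homotopy of $Z_p$-spaces and applications*, J. Math. Kyoto Univ. 11 (1971).
- [Ts] E. Tsukada, *Invariant sequences in Brown–Peterson homology and some applications*, Hiroshima Math. J. 10 (1980).
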